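\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Cheng--Yau ellipsoid and the reverse Urysohn inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp reverse Urysohn inequality in all sufficiently high dimensions: every convex body which is not a simplex has an affine image whose mean width is strictly smaller than that of the regular simplex of the same volume. This is the analogue for the mean width of Ball's reverse isoperimetric inequality. John's ellipsoid is replaced by the ellipsoid given by the Cheng--Yau metric of a convex cone, and the Brascamp--Lieb inequality by a maximum principle.
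\end{abstract}
\maketitle

\section{Introduction and notation}

Among convex bodies of a given volume, the Euclidean ball has the smallest surface area and the smallest mean width. Neither quantity is bounded above, so the reverse problems are posed up to affine maps: each body is put in its best position and one asks which body is then the worst. For the surface area, Ball \cite{B} showed that the answer is the simplex. He deduced it from the fact that the simplex has the largest volume relative to its John ellipsoid. Alonso-Guti\'errez, Gonz\'alez Merino, Jim\'enez and Villa \cite{AGJV} extended this ellipsoid to log-concave functions, found that the extremal functions are again built on simplices, and obtained reverse Sobolev-type inequalities.

This method does not reach the mean width $w(K)$ of a convex body $K\subseteq\R^d$. In John's position the regular simplex has the largest mean width \cite{Ba}, but it also has the largest volume, and nothing sharp follows for the quotient $w(K)/|K|^{1/d}$. The planar problem was solved by Gustin \cite{G}. In general, the work of Figiel and Tomczak-Jaegermann \cite{FT} and Pisier (see \cite{P}) gives a position in which the quotient is at most $C\log d$ times that of the ball. The optimal order $\sqrt{\log d}$ was obtained recently by Paouris and Pathak \cite{PP} and by Bizeul \cite{Bi}. Thus the simplex is extremal up to a constant factor. The identification of the extremal body is recorded as an open problem in \cite{PP}. In Section \ref{sec:final} we will solve it in high dimensions.

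\begin{thm}\label{main}
There exists $d_0$ with the following property. Let $d\geq d_0$, let $K\subseteq\R^d$ be a convex body and let $\Delta_d$ be a regular simplex. Then
$$
\min_{T\in GL(d)}\frac{w(TK)}{|TK|^{1/d}}\leq\frac{w(\Delta_d)}{|\Delta_d|^{1/d}},
$$
with equality if and only if $K$ is a simplex.
\end{thm}

Our position treats a body and its polar alike. It therefore also gives an $MM^*$ estimate with the constant of the regular simplex, up to a polynomially small error.

\begin{thm}\label{polar}
Let $d\ge d_0$ and let $\Delta_d$ be centered at the origin. Every convex body in $\R^d$ has an affine image $K$, with the origin in its interior, such that
$$
w(K)\le(1+d^{-900})\,w(\Delta_d)\qquad\text{and}\qquad w(K^\circ)\le(1+d^{-900})\,w(\Delta_d^\circ).
$$
\end{thm}

\begin{rmk}
The value of $d_0$ given by the proof is very large, and we claim nothing for smaller $d$. Theorem \ref{main} uses the recent entropy inequality \eqref{entropy}, through Lemma \ref{volume}. Theorem \ref{polar} does not depend on it.
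\end{rmk}

In Section \ref{sec:CY} we regard $K$ as a section of a cone, on which it defines a log-concave function, and we let the section vary. Such projective variations were used by Klartag \cite{K} for the Mahler volume. We measure each section in the Cheng--Yau metric, in which its volume is at least that of the simplex, and we compute the Laplacian of its mean width. The result involves a Gaussian random matrix. In Sections \ref{sec:spikes} and \ref{sec:spectrum} we show that the largest eigenvalues of this matrix come from almost orthogonal directions, which behave like the vertices of a simplex. In Section \ref{sec:diff} we deduce a differential inequality to which the maximum principle applies.

We will use the following known results.
\begin{itemize}
\item The sharp entropy bound \cite[Theorem 1.2]{O}: every log-concave probability density $u$ on $\R^n$ satisfies
\begin{equation}\label{entropy}
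-\int u\log u\ge n+\tfrac12\log\det\operatorname{Cov}(u).
\end{equation}
\item The correlation inequality of Nakamura and Tsuji \cite{NT}: if the convex sets $L_1,\dots,L_m$ have barycenter $0$ for the standard Gaussian measure $\gamma$, then $\gamma(\bigcap L_i)\ge\prod\gamma(L_i)$.
\item The inequality of Lieb and Tropp \cite{T}: for independent symmetric random matrices $X_i$ and a fixed symmetric matrix $S$,
\begin{equation}\label{lieb}
\E\tr\exp\Big(S+\sum X_i\Big)\le\tr\exp\Big(S+\sum\log\E e^{X_i}\Big).
\end{equation}
\end{itemize}

Let us fix the notation. We put $n=d+1$ and we let $G$ be a standard Gaussian vector in $\R^n$. The standard normal density and distribution function are $\varphi$ and $\Phi$. We write $\Delta$ for the convex hull of the canonical basis of $\R^n$, and
$$
s=\sqrt{2\log n},\quad \tau=s-s^{-1/2},\quad w_n=\E\max_kG_k,\quad W_n=\E\max\{\tau,\max_kG_k\}.
$$
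Since $n(1-\Phi(\tau))\ge e^{\sqrt s}/(Cs)$, we have $0\le W_n-w_n\le n^{-1000}$ for large $n$.

The letter $C$ denotes absolute constants. The number $\eps>0$ is fixed and small in terms of all of them, and $n$ is large in terms of $\eps$. An event is \emph{negligible} if its probability is $O(n^{-10000})$. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$, and scalars are identified with multiples of the identity $I$.

By \cite{T}, a Gaussian or Rademacher series of $n\times n$ symmetric matrices $S_i$ has norm at most $Cs\|\sum S_i^2\|^{1/2}$ outside a negligible event. The matrix Bennett and Chernoff inequalities in \cite{T} give the following.
\begin{itemize}
\item[(M)] Let $X_i$ be independent with $\|X_i\|\le L$. Assume that they are centered with $\|\sum\E X_i^2\|\le n^{-0.06}L^2$, or positive semidefinite with $\|\sum\E X_i\|\le n^{-0.06}L$. Then $\|\sum X_i\|\le CL$ outside a negligible event.
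\end{itemize}

If $A$ is a symmetric $3$-tensor, $A_v$ is the matrix $A(v,\cdot,\cdot)$, the $A_k$ are its slices in the canonical basis, and $R_A=\sum_kA_k^2$. Thus $A_uv=A_vu$ and $\ip{R_Au}{v}=\tr(A_uA_v)$.

\section{The Cheng--Yau position of a convex body}\label{sec:CY}

In this section we define the position, estimate the volume, and compute the Laplacian of the mean width.

Let $\mathcal C\subseteq\R^n$ be an open convex cone whose closure contains no line, and let $\mathcal C^*$ be its closed dual cone. By a theorem of Cheng and Yau \cite{CY}, there is a unique smooth convex function $F$ on $\mathcal C$ which tends to $+\infty$ at the boundary and satisfies
$$
\det\nabla^2F=e^{2F}.
$$
We have $F(tx)=F(x)-n\log t$. The Legendre transform of $F$ is, up to a reflection and a constant, the solution for the dual cone. By a theorem of Calabi \cite{Ca}, the metric $\nabla^2F$ has nonpositive Ricci curvature. These facts can be found in this form in \cite{F}, \cite{H}.

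\begin{df}
For $x\in\mathcal C$, let $K_x=\{p\in\mathcal C^*:\ip px=1\}$, with the Euclidean structure $\nabla^2F(x)^{-1}$. We say that $K_x$ is in Cheng--Yau position.
\end{df}

Every convex body in $\R^d$ is an affine image of some $K_x$. When $x$ is fixed we choose linear coordinates with $\nabla^2F(x)=I$, so that $F(x)=0$, and we write $\one$ for $x$. Let $A=-\frac12\nabla^3F(x)$ and $D=I-R_A$. Homogeneity gives $\nabla F(x)=-\one$, and
\begin{equation}\label{tensor}
|\one|^2=n,\qquad A_{\one}=I,\qquad \tr A_v=\ip v\one,\qquad 0\le D\le I.
\end{equation}
The first two relations come from homogeneity and the third from differentiating the equation. The last is Calabi's theorem, since the Ricci tensor is $R_A-A_{\one}$. In particular $|A(v,v,v)|\le|v|^3$, so $F$ is a self-concordant barrier \cite{NN}.

\begin{lemma}\label{volume}
The body $K_x$ is contained in the unit ball, and $|K_x|\ge|\Delta|$.
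\end{lemma}
\begin{proof}
By self-concordance the open unit ball centered at $x$ lies in $\mathcal C$. Hence $|p|\le\ip px$ on $\mathcal C^*$.

Let $U(y)=\log\int_{\mathcal C^*}e^{-\ip py}dp$. The log-concave density $e^{-\ip py-U(y)}$ on $\mathcal C^*$ has entropy $n+U(y)$ and covariance $\nabla^2U(y)$. By \eqref{entropy}, $\det\nabla^2U\le e^{2U}$.

For $t>0$, the map $L_ty=y+t\ip y\one\one$ sends $\overline{\mathcal C}\setminus\{0\}$ into $\mathcal C$, and $F_t=F\circ L_t+\log\det L_t$ solves the same equation as $F$. The function $F_t-U$ is $0$-homogeneous and tends to $-\infty$ at the boundary rays, so it attains its maximum. At that point $\nabla^2F_t\le\nabla^2U$, whence $F_t\le U$ there, and therefore everywhere. Letting $t\to0$ we get $U(\one)\ge0$. Finally, $e^{U(\one)}=(n-1)!\,|K_x|/\sqrt n=|K_x|/|\Delta|$.
\end{proof}

Let $h$ be the support function of $K_x$. Since $K_x$ lies in a hyperplane,
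$$
\frac{\E h(G)}{w_n}=\frac{w(K_x)}{w(\Delta)}.
$$
We will work with the slightly larger quantity
$$
W(x)=\E\max\{h(G),\tau\}=\tau+\int_\tau^\infty\PP\big(tx-\nabla^2F(x)^{-1/2}G\notin\mathcal C\big)\,dt .
$$
It is smooth, bounded and $0$-homogeneous on $\mathcal C$. Let
$$
\mathcal L=\sum_{k,l}(\nabla^2F)^{-1}_{kl}\,\partial_k\partial_l+\ip x\nabla
$$
be the Laplacian of the metric. For a convex Lipschitz function $f$ on $\R^n$ we write $p=\nabla f(G)$, $H=\nabla^2f(G)$, $M=f(G)-A_G$, and
$$
\mathcal Q(f)=\E\big[\tr(HM^2)+2\ip{Mp}p-\ip{Dp}G\big].
$$
Here $H$ may be a measure. One integration by parts turns $\mathcal Q(f)$ into the expectation of a polynomial in $G$, $f$ and $p$.

\begin{lemma}\label{laplacian}
$\mathcal LW(x)=\mathcal Q(\max\{h,\tau\})$.
\end{lemma}
\begin{proof}
By homogeneity $\mathcal LW(x)=\sum_k\partial_k^2W(x)$. Differentiating the equation twice gives $\sum_k\partial_k^2\nabla^2F=4R_A+2I$ at $x$. Hence $S=(\nabla^2F)^{-1/2}$ satisfies $\partial_kS=A_k$ and $\sum_k\partial_k^2S=-D$ at $x$.

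We have $h(v+t\one)=h(v)+t$, and $W(x')=\E\max\{y,\tau\}$, where $y$ solves $h(S(x')G-yx')=0$. Replace $h$ by a mollification, which keeps the first identity. Implicit differentiation at $x$ gives, with $M=h-A_G$,
$$
\nabla y=-M\nabla h,\qquad \sum_k\partial_k^2y=\tr(\nabla^2h\,M^2)+2\ip{M\nabla h}{\nabla h}-\ip{D\nabla h}G .
$$
If $\chi$ is a smooth convex approximation of $\max\{\cdot,\tau\}$ and $f=\chi(h)$, it follows that
$$
\sum_k\partial_k^2\,\E\chi(y)=\E\big[\tr(\nabla^2f\,M^2)+2\ip{M\nabla f}{\nabla h}-\ip{D\nabla f}G\big].
$$
Now remove both approximations. The left side converges, because in the integral formula for $W$ all derivatives fall on the Gaussian density. In the limit, $\nabla f$ and $\nabla^2f$ are supported on $\{h\ge\tau\}$, where $h=f$.
\end{proof}

\section{Spikes of the cubic form}\label{sec:spikes}

From now until the end of Section \ref{sec:diff} the point $x$ is fixed. For the simplex, $A=\sum e_i^{\otimes3}$ for an orthonormal basis $(e_i)$. In this section we extract the part of a general $A$ which has nearly this form, and we show that the rest is smaller.

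\begin{df}
A unit vector $e$ is a spike if $A_ee=ae$ with $a\ge1-\eps$.
\end{df}

Fix a maximal family of spikes $e_1,\dots,e_m$, possibly empty, such that $\rho_{ij}=\ip{e_i}{e_j}\le\frac12$ for $i\ne j$. Write $A_{e_i}=a_ie_i\otimes e_i+N_i$, so that $N_ie_i=0$, and put
$$
\alpha_i=1-a_i,\qquad\nu_i=\|N_i\|_2,\qquad\delta_i=\alpha_i^2+\nu_i^2,\qquad \dd=(n-m)_++\sum_i\delta_i .
$$
Since $a_i^2+\nu_i^2\le1$, we have $\delta_i\le3\eps$. The number $\dd$ vanishes for the simplex, and all the errors below will be measured against it. Let
$$
P=\sum_i e_i\otimes e_i,\qquad B=A-\sum_ia_ie_i^{\otimes3}.
$$

\begin{lemma}\label{spikes}
\begin{enumerate}
\item $\sum_{j\ne i}\rho_{ij}^2\le10\nu_i^2$, $\ P\le1+C\eps$, and $m\le n+10\sum\delta_i$.
\item $R_B\le I-(1-C\eps)P$, $\ \|B_{e_i}\|_2\le C\nu_i$, and $\tr R_B\le C\dd$.
\item $\|B_v\|\le1-\eps/4$ for every unit vector $v$.
\end{enumerate}
\end{lemma}
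\begin{proof}
We have $a_j\rho_{ij}=A(e_i,e_j,e_j)=a_i\rho_{ij}^2+\ip{N_ie_j}{e_j}$, so $|\rho_{ij}|\le3|\ip{N_ie_j}{e_j}|$ for $j\neq i$. Let $\varrho_i=\sum_{j\ne i}\rho_{ij}^2$. The Gram matrix of the matrices $e_j\otimes e_j$ has norm at most $1+\max\varrho_j$. Hence $\varrho_i\le9(1+\max\varrho_j)\nu_i^2$, which gives $\varrho_i\le10\nu_i^2$.

With $v_i=\ip v{e_i}$,
$$
0\le\|B_v\|_2^2=\|A_v\|_2^2-2\sum_i a_i^2v_i^2+\sum_{i,j}a_ia_jv_iv_j\rho_{ij}^2\le|v|^2-(1-C\eps)\sum_i v_i^2 .
$$
This bounds $R_B$ and $P$. The identity $\|I-P\|_2^2=n-m+\sum\varrho_i$ bounds $m$. Moreover $B_{e_i}=N_i-\sum_{j\ne i}a_j\rho_{ij}e_j\otimes e_j$ has Hilbert--Schmidt norm at most $C\nu_i$. As $I\le(I-P)^2+2P$, we get $\tr R_B\le\|I-P\|_2^2+2\sum\|B_{e_i}\|_2^2\le C\dd$.

For (3), Banach's theorem on symmetric multilinear forms shows that it is enough to bound $B(u,u,u)$ for $|u|=1$. Suppose $B(u,u,u)>1-\eps/4$. By (2), $\ip{Pu}u\le3\eps/4$, so $A(u,u,u)>1-\eps$ and $\|A_u-u\otimes u\|_2\le C\sqrt\eps$. On the boundary of the spherical cap $\{\ip vu\ge0.9\}$ we then have $A(v,v,v)\le0.9^3+0.44^3+C\sqrt\eps<0.9$. The maximum on the cap is thus attained at an interior point $e$, which is a spike. But $\ip e{e_i}\le\sqrt\eps+0.44\le\frac12$ for all $i$, contradicting maximality.
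\end{proof}

Define $b_i$ by $\ip{b_i}v=\tr(N_iA_v)$. Then $|b_i|\le\nu_i$, and $b_i=\nu_i^2e_i+b_i^\perp$ with $b_i^\perp\perp e_i$. By \eqref{tensor},
\begin{equation}\label{De}
De_i=(1-a_i^2)e_i-b_i,\qquad \ip{e_i}\one=a_i^{-1},\qquad\ip{b_i}\one=a_i^{-1}-a_i .
\end{equation}
We will compare $K_x$ with the convex hull of the vectors
$$
q_i=\Big(1-\frac{\alpha_i^2}4+\frac{\delta_i}{20}\Big)e_i-\frac{b_i}2=\Big(1-\frac{\delta_i}5-\frac{\nu_i^2}4\Big)e_i-\frac{b_i^\perp}2 .
$$
They satisfy $\ip{q_i}\one\ge1$ and $|q_i|\le1-\delta_i/6$. Let $q_i'=(1+\delta_i/20)q_i$, so that $|q_i'|\le1-\delta_i/10$, and put
$$
\lambda_i=\ip{q_i}G,\qquad\lambda=\max\{\tau,\max_i\lambda_i\},\qquad\lambda'=\max\{\tau,\max_i\ip{q_i'}G\}\ge\lambda .
$$
The next proof uses the tilting method of Mulgund \cite{M}.

\begin{lemma}\label{target}
$\E\lambda'\le W_n-\dd/(Cns^2)$.
\end{lemma}
\begin{proof}
For $t\in\R$ let $r=\varphi(t)/\Phi(t)$. The number $b=t+r$ increases from $0$ to $\infty$ with $t$. Put $\Gamma(b)=-\log\Phi(t)-r^2/2$. Then $\Gamma'(b)=-r$, $\Gamma(0^+)=\infty$, and $\Gamma(b)\sim1-\Phi(b)$ as $b\to\infty$. The function $e^{ry}1_{\{y\le b\}}$ has Gaussian barycenter $0$ and Gaussian integral $e^{-\Gamma(b)}$. For unit vectors $u_i$ and such pairs $(r_i,\beta_i)$ we have
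\begin{equation}\label{product}
\E\prod_ie^{r_i\ip{u_i}G}1_{\{\ip{u_i}G\le \beta_i\}}\ge e^{-\sum\Gamma(\beta_i)} .
\end{equation}
Indeed, apply \cite{NT} in $\R^n\times\R^{mk}$ to the sets
$$
\big\{(v,\xi):\ \ip{u_i}v\le \beta_i^{(k)},\ \ k|\xi_{il}|\le1+r_i\ip{u_i}v/k\ \text{ for }1\le l\le k\big\},
$$
where $\beta_i^{(k)}\to \beta_i$ is chosen to center them. Integrating in $\xi$ and letting $k\to\infty$ gives \eqref{product}.

Fix $t\ge\tau$. Put $u_i=q_i'/|q_i'|$ and $\beta_i(z)=(t-\ip{q_i'}z)/|q_i'|$. Let $z$ minimize $|z|^2/2+\sum\Gamma(\beta_i(z))$. Then $z=-\sum r_iu_i$, so translating $G$ by $z$ and using \eqref{product} gives
$$
-\log\PP(\lambda'\le t)\le\frac{|z|^2}2+\sum_i\Gamma(\beta_i(z))\le\frac{nr^2}2+\sum_i\Gamma\big(b(1+\delta_i/10)\big).
$$
The second inequality compares $z$ with $-r\one$. Since $-\Gamma'/\Gamma\ge b/2$ on $[b,\infty)$, the last sum is at most $\Gamma(b)\sum(1-20\delta_i)\le\Gamma(b)(n-\dd)$. Therefore
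$$
\PP(\lambda'\le t)\ge\Phi(t)^n\big(1+\dd\,\Gamma(b)\big).
$$
Integrate over $t\ge\tau$. On $[s,s+1/s]$ we have $\Phi(t)^n\ge\frac12$ and $\Gamma(b)\ge1/(Cns)$.
\end{proof}

We now show that the absence of spikes improves the exponential moments of $B_G$. The proof is most easily written in the language of quantum measurements. The use of the entropy chain rule follows information-theoretic proofs of de Finetti theorems, such as \cite{BH}.

\begin{lemma}\label{gap}
Let $\xi=(\log\log n)^{-7}$. Then $I\le\E e^{B_G}\le I+R_B$ and $\E e^{B_G}\le e^{1/2}-\xi$.
\end{lemma}
\begin{proof}
Let $V:\R^n\to\R^n\otimes\R^n$, $Vv=B_v$, so that $V^*V=R_B\le I$. By Wick's formula, $\E B_G^{2k}$ is a sum of $(2k-1)!!$ terms. Each is a product of copies of $V$, copies of $V^*$ and permutations of tensor factors, starting with $V$ and ending with $V^*$ (compare \cite{Bu}). Its quadratic form is thus at most that of $R_B$. This proves the first assertion.

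Suppose that the second fails at a unit vector $v$. Then every Wick term of order at most $6$ has value at least $1-C\xi$ at $v$. Put
$$
Y=B_v,\qquad D_B=I-R_B,\qquad \mathcal N=\sum_{a,b}[B_a,B_b]^*[B_a,B_b].
$$
Since $Y^2=\sum_aB_av\otimes B_av$, we have $\tr Y^2\ge1-C\xi$, and the following quantities are at most $C\xi$:
$$
\tr(D_BY^2),\qquad\sum_a\tr(B_aD_BB_aY^2),\qquad\tr(\mathcal NY^2),\qquad \ip{\mathcal Nv}v .
$$
Indeed, each is a difference of two Wick terms, up to a factor $2$. The symmetry of $B$ gives, for every $u$,
$$
\sum_a\|[B_a,B_u]\|_2^2=\ip{\mathcal Nu}u=\sum_a|(B_a\otimes I)Vu-VB_au|^2 .
$$

Choose an isometry $U=V+V'$ from $\R^n$ into the symmetric tensors, with $V'^*V'=D_B$ and the range of $V'$ orthogonal to that of $V$. For a density matrix $\sigma$, let $\mathcal T\sigma$ be either partial trace of $U\sigma U^*$. Let $\rho=Y^2/\tr Y^2$. Then $\mathcal T\rho$ is within $C\sqrt\xi$ of $\sum B_a\rho B_a$ in trace norm, and commuting $B_a$ with $Y$ shows that the latter is within $C\sqrt\xi$ of $\rho$. Thus $\|\mathcal T^k\rho-\rho\|_1\le Ck\sqrt\xi$. The matrix
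$$
\mathcal K=\sum_a\big((B_a\otimes I)U-UB_a\big)^*\big((B_a\otimes I)U-UB_a\big)
$$
is at most $4$, and also at most $3(\mathcal N+D_B+\sum B_aD_BB_a)$. Consequently
\begin{equation}\label{move}
\tr(\mathcal K\,\mathcal T^k\rho)\le C(k+1)\sqrt\xi .
\end{equation}

Start from the unit vector $Y/\|Y\|_2\in\R^n\otimes\R^n$. Keep the first factor, labeled $0$. Apply $U$ to the second factor, then to each of the two new factors, and so on, up to depth $l=\lceil2\log_2\log n\rceil$. We obtain a unit vector $\Psi$ with factors $0,1,\dots,2^l$. Let $B_G^{(j)}$ denote $B_G$ acting on the factor $j$. Moving $B_G$ along a branch of the tree by means of \eqref{move}, we get for every $j$
\begin{equation}\label{agree}
\big(\E|(B_G^{(0)}-B_G^{(j)})\Psi|^2\big)^{1/2}\le Cl^{3/2}\xi^{1/4}=o(1).
\end{equation}

Take independent copies $G^j$ of $G$. On each factor $j\ge1$ measure the observable $B_{G^j}$, and call the outcome $o_j$. Let $\sigma_j$ be the state of the factor $0$ given $(G^i,o_i)_{i\le j}$. This is a martingale with mean $\rho$, and its von Neumann entropy lies in $[0,\log n]$. The expected loss of entropy at step $j$ is the expected relative entropy of $\sigma_j$ with respect to $\sigma_{j-1}$. By Pinsker's inequality, some $j$ satisfies
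$$
\E\|\sigma_j-\sigma_{j-1}\|_1^2\le2^{1-l}\log n=o(1).
$$

Fix $L$ and let $\pi(t)$ be the projection of $t$ onto $[-L,L]$. Then $\E(B_G-\pi(B_G))^2\le3/L^2$. By \eqref{agree},
$$
\E\big[\pi(o_j)\tr(\sigma_j\,\pi(B_{G^j}))\big]\ge\E\tr(\rho\,\pi(B_G)^2)-o(1)\ge1-C/L-o(1).
$$
We may replace $\sigma_j$ by $\sigma_{j-1}$, which is independent of $G^j$. Since $\E o_j^2\le1$, the Cauchy--Schwarz inequality and the removal of $\pi$ give
$$
\E\sum_a\big(\tr(\sigma_{j-1}B_a)\big)^2\ge1-C/L-o(1).
$$
By Lemma \ref{spikes}(3) the left side is at most $(1-\eps/4)^2$. This is a contradiction when $L$, and then $n$, are large.
\end{proof}

\section{The spectrum away from the spikes}\label{sec:spectrum}

In this section we show that, apart from rare events, the eigenvalues of $A_G$ near $s$ come from the spikes. We put
$$
c=(\log\log n)^{-8},\qquad\kappa=10^{-5},\qquad t_0=0.999s,\qquad t_1=(1-\kappa)s,
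$$
$$
g_i=\ip{e_i}G,\qquad y_i=N_iG,\qquad T=\{i:g_i>t_0\},\qquad T_1=\{i:g_i>t_1-1\}.
$$
Thus $A_Ge_i=a_ig_ie_i+y_i$ and $y_i\perp e_i$. Define $Y_i\ge0$ by $\delta_iY_i^2=|y_i|^2+\ip{b_i^\perp}G^2$, with $Y_i=0$ if $\delta_i=0$. It is constant on lines parallel to $e_i$, and $\E e^{Y_i^2/5}\le C$.

For $i\ne j$, let $\varpi_{ij}$ be $s^3$ times the sum of the $L^2$ norms of the nine scalar products $\ip u{u'}$ with $u\in\{e_i,b_i,y_i\}$ and $u'\in\{e_j,b_j,y_j\}$. Let $\zeta_i=\min\{1,(g_i-t_0+2)_+\}$ and
$$
\vartheta=\sum_{i\ne j}\varpi_{ij}\zeta_i\zeta_j,\qquad\bar\vartheta=\sum_{i\ne j}\varpi_{ij}1_{\{\zeta_i\zeta_j>0\}} .
$$

\begin{lemma}\label{typical}
We have $\sum\varpi_{ij}^2\le Cs^8\dd$ and $\E\bar\vartheta^2\le\dd\,n^{-1.9}$. Outside a negligible event:
\begin{enumerate}
\item $\|A_G\|$, $\|B_G\|$, $|g_i|$ and $Y_i$ are at most $Cs$, and $|B_Ge_i|\le C\sqrt\eps s$;
\item each of the nine scalar products is at most $\varpi_{ij}$ in absolute value;
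\item at most $n^{0.003}$ of the $\zeta_i$ are positive, and $|T_1|\le n^{0.0001}$;
\item no interval of length $2n^{-0.01}$ contains more than $C$ of the numbers $a_ig_i$, $i\in T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Items (1) and (2) are standard tail bounds for Gaussian series and for polynomials of degree at most two. Item (3) follows from Gaussian concentration for the $2$-Lipschitz function $(\sum(g_i-t)_+^2)^{1/2}$, with $t=t_0-3$ and $t=t_1-2$. Here we use $m\le2n$.

For (4), the Gram matrix of $k$ spikes is within $C\sqrt{k\eps}$ of $I$. If $k$ is an absolute constant, $k$ given indices therefore form such a cluster with probability at most $Cn^{-0.997k-0.01(k-1)}$. The union bound is negligible when $k$ is large enough.

Since $b_j=R_Ae_j-a_j^2e_j$ and $y_j=A_Ge_j-a_jg_je_j$, the matrices $\sum e_j\otimes e_j$, $\sum b_j\otimes b_j$ and $\sum y_j\otimes y_j$ are at most $C(1+\|A_G\|^2)$. Also $|b_i|^2\le\nu_i^2$ and $\E|y_i|^4\le3\nu_i^4$. Together with Lemma \ref{spikes}(1), this bounds $\sum\varpi_{ij}^2$. Finally $\PP(\zeta_i\zeta_j>0)\le n^{-1.99}$, so the Cauchy--Schwarz inequality and (3) bound $\E\bar\vartheta^2$.
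\end{proof}

We call $G$ \emph{typical} if (1)--(4) hold. Let $\Xi$ be the matrix with columns $\zeta_iy_i/\sqrt{1+|y_i|^2}$, and put
$$
A^\flat=B_G+\sum_i\min\{a_ig_i,t_1\}\,e_i\otimes e_i,\qquad \ell(G)=\lambda_{\max}\Big(A^\flat+\frac{\kappa s}{20}(\Xi\Xi^*)^{1/2}\Big).
$$
The function $\ell$ is $Cs$-Lipschitz. Indeed, $\sum|N_iv|^2\le C|v|^2$, and $\Xi\mapsto(\Xi\Xi^*)^{1/2}$ is $\sqrt2$-Lipschitz in the Hilbert--Schmidt norm. If $G$ is typical and $\vartheta\le1$, then $\|\Xi\|\le2$.

\begin{lemma}\label{spectrum}
$\PP\big(\ell(G)>(1-c)s\big)\le\dd\,n^{-1-c}+O(n^{-10000})$.
\end{lemma}
\begin{proof}
We first study $X=B_G+0.3s(I-R_B)$. Let $\omega(t)=e^t-1-t\ge0$ and $\beta^2=\lceil s^2\rceil$. Apply \eqref{lieb} to $\beta^2$ independent copies of $B_G$. Lemma \ref{gap} and $\tr R_B\le C\dd$ give $\E\tr\omega(\beta B_G)\le C\dd\,e^{(1-\xi)\beta^2/2}$. Hence
$$
\PP\big(\lambda_{\max}(B_G)>(1-\xi/4)s\big)\le C\dd\,n^{-1-\xi/2}.
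$$
Applied to the Gaussian series itself, \eqref{lieb} gives $\E\tr\omega(sB_G-as^2R_B)\le C\dd\,e^{(1/2-a)s^2}$ for $a\in\{0,0.4\}$. So, for $|u|\le0.1$, the expected number of eigenvalues of $B_G+as(I-R_B)$ above $(1+u)s$ is at most $C\dd\,n^{-1-2u}$. The matrix $X$ is the average of these two matrices with weights $\frac14$ and $\frac34$. Taking $u=\xi/24$ and $u=-0.02$ we obtain
\begin{equation}\label{X}
\begin{gathered}
\PP\big(\lambda_{\max}(X)>(1-\xi/32)s\big)\le C\dd\,n^{-1-\xi/12},\\
\E\tr1_{\{X>0.98s\}}\le C\dd\,n^{-0.96}.
\end{gathered}
\end{equation}

Next we decouple $X$ from the set of large $g_i$. Since $P\le1+C\eps$, we can write
$$
G=(1+C\eps)^{-1/2}\sum_i z_ie_i+G_0,
$$
with independent standard normal $z_i$ and an independent Gaussian vector $G_0$. Outside a negligible event $|g_i-z_i|\le C\sqrt\eps s$ for all $i$. Let $J=\{i:|z_i|>0.28s\}$, $P_J=\sum_{i\in J}e_i\otimes e_i$, and $q=\PP(i\in J)\le n^{-0.078}$. For $i\in J$, replace $z_i$ by an independent normal variable conditioned to lie in $[-0.28s,0.28s]$. This gives $\tilde z$, $\tilde G$ and $\tilde X$, which are independent of $J$ and $(z_i)_{i\in J}$.

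Condition on $\tilde z$ and $G_0$. Then $u=G-\tilde G$ is a sum of independent vectors, with mean $\bar u=-q(1+C\eps)^{-1/2}\sum\tilde z_ie_i$. The $\tilde z_i$ are symmetric, so $\|A_{\bar u}\|,\|B_{\bar u}\|\le Cqs^2$ and $\|A_{\tilde G}\|\le Cs^2$ outside a negligible event. Apply (M) first to $B_{u-\bar u}$, after truncating the $z_i$ at $Cs$, and then to $\sum_{i\in J}v_i\otimes v_i$ with $v_i=(\tilde X-0.3s)e_i$. Outside a negligible event we get
\begin{equation}\label{decoupled}
\|X-\tilde X\|=\|B_u\|\le C\sqrt\eps s,\qquad\|(\tilde X-0.3s)P_J^{1/2}\|\le C\sqrt\eps s .
\end{equation}

Let $\Pi=1_{\{\tilde X>0.99s\}}$. By \eqref{X} and \eqref{decoupled}, $\E\tr\Pi\le C\dd\,n^{-0.96}$ once a negligible event is discarded. Each of
$$
\|\Pi A_{u-\bar u}\|_2^2,\qquad\|\Pi B_{u-\bar u}\|_2^2,\qquad\sum_{i\in J}|\Pi e_i|^2,\qquad\sum_{i\in J}|\Pi A_{\tilde G}e_i|^2
$$
has conditional expectation at most $Cqs^4\tr\Pi$. So all four are at most $s^{-6}$, and $\vartheta\le1$, outside a further event of probability $\dd\,n^{-1.02}$.

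Discard all these events and the one in \eqref{X}. If $i\notin J$, then $a_ig_i\le0.29s$ and $\zeta_i=0$. By Lemma \ref{spikes}(2), the matrix which defines $\ell(G)$ is therefore at most $\tilde X+Z$, where
$$
Z=B_u+(0.7-\kappa/2)sP_J+\frac{\kappa s}{20}(\Xi\Xi^*)^{1/2}.
$$
Since $y_i=(A_{\tilde G}+A_u-a_ig_i)e_i$, the four bounds give $\|Z\Pi\|\le1$. Thus, up to an error of norm $C$, $\tilde X+Z$ is the direct sum of $\Pi X\Pi$ and a compression of $X_0+Z$, where $X_0=\min\{\tilde X,0.99s\}$.

The first block is at most $(1-\xi/32)s$. For the second, let $Q=1_{\{P_J\ge\sqrt\eps\}}$. By \eqref{decoupled}, $\|(X_0-0.3s)Q\|\le C\eps^{1/4}s$. Hence
$$
X_0\le0.3sQ+0.99s(I-Q)+C\eps^{1/4}s,\qquad P_J\le Q+C\sqrt\eps .
$$
It follows that $X_0+Z\le(1-\kappa/4)s$. Since $c=o(\xi)$, the lemma follows.
\end{proof}

\section{A differential inequality for the mean width}\label{sec:diff}

The aim of this section is the following estimate, in which $W=W(x)$.

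\begin{proposition}\label{key}
$\mathcal LW\ge2(W-W_n)-n^{-1000}$. If moreover $\mathcal LW\le2(W-W_n)+n^{-400}$, then $K_x$ contains $n$ points whose Gram matrix is within $n^{-100}$ of $I$.
\end{proposition}

Let $f=\max\{h,\tau\}$ and $\mu=f-\lambda$. By Lemma \ref{laplacian} we have to estimate $\mathcal Q(f)$. We begin with two reductions.

First, we replace $f$ by its Gaussian convolution at scale $n^{-5000}$. It is still convex, $1$-Lipschitz and at least $\tau$. Now $0\le H\le n^{5000}$ and $\ip pG\le f(2G)-f(G)\le f+1$. The function changes uniformly by at most $n^{-4999}$. Since $\E\tr H\le\sqrt n$ for both functions, integration by parts shows that the gradient changes by at most $n^{-2400}$ in $L^2$. So $\mathcal Q(f)$ changes by at most $n^{-2000}$. For the original function, $\ip pG=f1_{\{f>\tau\}}$, and $\mu\le0$ when $f=\tau$. Hence
\begin{equation}\label{euler}
\E\frac\mu\lambda\ip pG\ge\E\mu+\E\frac{\mu^2}\lambda-n^{-2000}.
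\end{equation}
Negligible events contribute at most $n^{-2000}$ to every expectation below. For this reason, pointwise estimates are stated for typical $G$ only.

Second, suppose that $W\ge C_0s$ for a large absolute constant $C_0$. By Gaussian concentration $M\ge2$ outside a negligible event. Since $\E\ip{Dp}G=\E\tr(DH)$ and $\E\tr H=\E\ip pG\geq W-1$, we get $\mathcal Q(f)\ge3W-4$. Then the first assertion holds and the second is vacuous. So we may assume that $f\le Cs$ for typical $G$.

We now introduce the quantities attached to each spike:
$$
p_i=\ip p{e_i},\qquad H_{ii}=\ip{He_i}{e_i},\qquad M_i=f-a_ig_i,\qquad x_i=\lambda-\lambda_i\ge0 .
$$
We have $Me_i=M_ie_i-y_i$ and
\begin{equation}\label{close}
|\lambda_i-g_i|\le C(\delta_is+\sqrt{\delta_i}\,Y_i)\le C\sqrt{\delta_i}\,s,\qquad |M_i-\mu-x_i|\le C\sqrt{\delta_i}\,s .
\end{equation}
In particular, $g_i\le t_1$ implies $M_i,x_i\ge\kappa s/2$.

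Along a line parallel to $e_i$, the slope $p_i$ is an increasing function of $g_i$. Let $p_i^0$ be its value at the point of the line where $g_i=t_0$. For $i\in T$ put $\hat p_i=p_i-p_i^0\in[0,2]$. Integrating by parts along these lines, for every locally Lipschitz $u$ of polynomial growth,
\begin{equation}\label{parts}
\E\,1_{\{i\in T\}}H_{ii}\,u=\E\,1_{\{i\in T\}}\,\hat p_i\,(g_iu-\partial_{e_i}u).
\end{equation}

Let $\chi_i=\min\{1,(g_i-t_1+1)_+\}$, $\Lambda=I-\sum\chi_ie_i\otimes e_i$ and $r=\Lambda p$. Let $\theta=1/(c^2s)$, let $\Theta_i$ be the projection of $M_i$ onto $[-\theta,\theta]$, and put
$$
\psi_i=2\Theta_iM_i-\Theta_i^2,\qquad \sigma_i=\frac1s\Big(\delta_iY_i^2+\frac{\min\{1,\delta_iY_i^2\}}c\Big).
$$
Note that $\partial_{e_i}\psi_i=2\Theta_i(p_i-a_i)$ and
\begin{equation}\label{huber}
\psi_i\ge|\Theta_iM_i|,\qquad|M_i-\Theta_i|\le c^2s\psi_i,\qquad M_i^2\le Cs^2\psi_i .
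\end{equation}

We will show that $\mathcal Q(f)$ contains a positive multiple of the expectation of
$$
\mathcal R=|r|^2+\sum_{i\in T}\hat p_i\,(x_i+s\psi_i+s\delta_i).
$$
A random variable is \emph{admissible} if its expectation is at most
$$
o(1)\Big(\E\mathcal R+\E\frac{\mu^2}\lambda+\E(\lambda'-\lambda)+\frac{\dd}{ns^3}\Big)+O(n^{-2000}),
$$
where $o(1)$ depends only on $n$. We write $X\gtrsim X'$ if $X'-X$ is admissible. Finally, let $\mathcal B$ be the event that $\ell(G)>(1-c)s+1$ or $\vartheta>n^{-0.15}$.

\begin{lemma}\label{errors}
The following are admissible:
\begin{enumerate}
\item $n^{0.3}\vartheta^2(1+\tr H)$ and $s^{10}(1+\tr H)1_{\mathcal B}$;
\item $c^{-1}s\sum_{t_0<g_i\le t_1}\hat p_i$ and $n^{-0.001}\sum_{T_1}(s^2\delta_i+\mu^2)$;
\item $n^{0.001}\sum_{T_1}(p_i^0)^2$ and $n^{-0.001}\sum_T(p_i^0)^2$;
\item $s\sum_{i\ne j\in T}\varpi_{ij}|p_ip_j|$;
\item $n^{-0.09}\sum_TH_{ii}M_i^2$.
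\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a weight $u\ge0$ we have $\E u\tr H=\E\ip p{uG-\nabla u}$, and the last integrand is at most $Csu+|\nabla u|$. Take $u=\vartheta^2$, for which $|\nabla u|\le4\bar\vartheta^2$, and $u=\min\{1,(\ell-(1-c)s)_+\}$. Then apply Lemmas \ref{typical} and \ref{spectrum}.

(2) If $g_i\le t_1$, then $s\psi_i\ge\kappa s/(2c^2)$. For the second sum use $\PP(i\in T_1)\le n^{-0.9999}$ and $|T_1|\le n^{0.0001}$.

(3) The variable $p_i^0$ is independent of $g_i$. By monotonicity, $|p_i|\ge|p_i^0|$ either when $t_0<g_i<t_0+1$ or when $t_0-1<g_i<t_0$, according to the sign of $p_i^0$. Both intervals have probability at least $n^{-0.9981}$, and at least $\PP(i\in T)/2$. For such $i$ we have $p_i=\ip r{e_i}+\sum_{j\ne i}\chi_jp_j\rho_{ij}$. Therefore
$$
n^{0.0018}\,\E\sum_{T_1}(p_i^0)^2+\E\sum_T(p_i^0)^2\le3\,\E\sum_{|g_i-t_0|<1}p_i^2\le C\,\E(|r|^2+\vartheta^2).
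$$

(4) If $\lambda_j\le\lambda_i$, then
$$
\varpi_{ij}|p_ip_j|\le\varpi_{ij}|p_j^0|+n^{-0.1}\hat p_jx_j+2\varpi_{ij}1_{\{|\lambda_i-\lambda_j|\le n^{0.1}\varpi_{ij}\}}.
$$
The first terms add up to at most $\vartheta(\sum_T(p_j^0)^2)^{1/2}$, which is handled by (1) and (3). The second add up to at most $n^{-0.09}\mathcal R$. For the third, conditioning on $\lambda_i-\lambda_j$ and estimating the tail of $g_i+g_j$ gives $\PP(i,j\in T,\ |\lambda_i-\lambda_j|\le t)\le Cn^{-1.99}t$. Now use $\sum\varpi_{ij}^2\le Cs^8\dd$.

(5) By \eqref{close}, $M_i^2\le C(s^2\delta_i+x_i^2+\mu^21_{\{g_i>t_1\}})$. The first term is harmless, because $\E1_{\{i\in T\}}H_{ii}\le2\varphi(t_0)\le n^{-0.99}$. By \eqref{parts}, the second contributes at most $Cs^2\E\sum_T\hat p_ix_i$.

For the third, fix a line parallel to $e_i$, parametrized by $t=g_i$. On it $\lambda_i$ has slope $1-O(\eps)$, and the other $\lambda_j$ have slope $O(\sqrt\eps)$. So there is $t_*$ with the following properties.
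\begin{itemize}
\item For $t\ge t_*$ we have $\lambda=\lambda_i$, and $\mu$ is convex.
\item For $t_0<t<t_*$ we have $x_i\ge(t_*-t)/2$ and, at typical points, $|\mu'|\le\hat p_i+|p_i^0|+2\vartheta$.
\end{itemize}
Let $S\subseteq[t_1,Cs]$ be a unit interval and let $S'$ be the concentric interval of length $3$. Since $0\le\hat p_i\le2$, we have $(\int_{S'\cap\{t<t_*\}}\hat p_i)^2\le C\int_{S'}\hat p_ix_i$. We claim that
$$
\sup_S\mu^2\le C\int_{S'}\big(\mu^2+\hat p_ix_i+(p_i^0)^2+\vartheta^2+1_{\{G\text{ not typical}\}}\big)\,dt .
$$
Take $S=[0,1]$ for simplicity. If $t_*\le-\frac12$, this is the interior estimate of a convex function by its $L^2$ norm. Otherwise, the $L^2$ norm and the total variation control $\mu$ on $S'\cap\{t\le t_*\}$. If $t_*<1$, then $\mu$ is convex on $[t_*,2]$, and its value at $t_*$ and its $L^2$ norm control it on $[t_*,1]$. This proves the claim.

Now $\int_SH_{ii}\,dt\le2$, and the Gaussian density varies by a factor $n^{o(1)}$ on $S'$. Summing over intervals, lines and indices, the third term contributes at most
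$$
n^{o(1)}\,\E\sum_{T_1}\big(\mu^2+\hat p_ix_i+(p_i^0)^2+\vartheta^2\big).
$$
After multiplication by $n^{-0.09}$ this is admissible.
\end{proof}

The next lemma reduces the three terms of $\mathcal Q(f)$ to sums over $T$. Put $\tilde D=D+2\mu/\lambda$.

\begin{lemma}\label{three}
We have
\begin{align}
-\ip{\tilde Dp}G&\gtrsim-\tr(\tilde D\Lambda^2H)-\sum_T\hat p_i\ip{\tilde De_i}G,\label{first}\\
\tr\big((M^2-\tilde D\Lambda^2)H\big)&\gtrsim\sum_T\hat p_i\big(g_i\psi_i+2(a_i-p_i)\Theta_i-Cc^{-2}\sigma_i\big),\label{second}\\
2\ip{Mp}p&\gtrsim\frac{|r|^2}6+\sum_T\hat p_i\,(2p_iM_i-C\sigma_i).\label{third}
\end{align}
\end{lemma}
\begin{proof}
We start with \eqref{first}. Split $p=\Lambda^2p+(I+\Lambda)\sum\chi_ip_ie_i$ and integrate the first part by parts. With $\chi_i'$ the derivative of $\chi_i$ in $g_i$, we find that $\E\ip{\tilde Dp}G$ is the expectation of
\begin{multline*}
\tr(\tilde D\Lambda^2H)+2\ip{\Lambda^2p}{\nabla(f/\lambda)}+\sum_i\chi_ip_i\ip{(I+\Lambda)e_i}{\tilde DG}\\
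-\sum_i\chi_i'\big(\ip{\tilde De_i}{e_i}\ip{\Lambda e_i}p+\ip{\tilde D\Lambda e_i}{e_i}p_i\big).
\end{multline*}
The second term is $2|r|^2/\lambda-2f\lambda^{-2}\ip r{\Lambda\nabla\lambda}$. When $\lambda=\lambda_i$ we have $\chi_i=1$, $|\Lambda\nabla\lambda|\le\vartheta+C\sqrt{\delta_i}$ and $\lambda'-\lambda\ge\delta_i\tau/20$. So this term is admissible.

Since $\Lambda e_i=(1-\chi_i)e_i-\sum_{j\ne i}\chi_j\rho_{ij}e_j$, the two sums together equal
$$
\sum_{T_1}p_ik_i+O\Big(\vartheta\sum_{T_1}(s\sqrt{\delta_i}+|\mu|)\Big),
$$
where $|k_i|\le C(s\sqrt{\delta_i}+|\mu|)$, and $k_i=\ip{\tilde De_i}G$ if $g_i>t_1$. Write $p_i=\hat p_i+p_i^0$ and use $2ab\le n^{0.001}a^2+n^{-0.001}b^2$ on the terms containing $p_i^0$ or $\vartheta$. Lemma \ref{errors}(1)--(3) gives \eqref{first}.

For the other two estimates we work outside $\mathcal B$. On $\mathcal B$, the inequalities \eqref{matrix} and \eqref{pp} below fail by at most $Cs^2$, which is admissible by Lemma \ref{errors}(1). Outside $\mathcal B$,
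$$
M^\flat:=f-A^\flat\ge\frac{cs}2+\frac{\kappa s}{40}\,\Xi\Xi^* .
$$
Write $[w]^2=\ip{M^\flat w}w$, and let $[\cdot]_*$ be the dual norm. Separating the indices with $|y_i|\ge1$, we get for any coefficients $u_i$
\begin{equation}\label{dual}
\Big[\sum_Tu_iy_i\Big]_*^2\le\frac Cs\sum_Tu_i^2|y_i|^2+\frac C{cs}\Big|\sum_{i\in T,\,|y_i|<1}u_iy_i\Big|^2 .
\end{equation}
For $|v|\le1$ put $v_i=\ip v{e_i}$, $w=v-\sum_Tv_ie_i$ and $\mathfrak m^2=\sum_TM_i^2v_i^2$. Then $\sum_T|\ip w{e_i}|\le\vartheta$, and so $\ip{Mw}w\ge[w]^2-Cs\vartheta^2$.

To prove \eqref{second}, use $|Mv|^2\ge2\ip{Mv}z-|z|^2$ with $z=\sum_T\Theta_iv_ie_i+\theta w$. Expanding, with $y=\sum_T(1+\Theta_i/\theta)v_iy_i$,
\begin{align*}
|Mv|^2&\ge\sum_T\psi_iv_i^2+2\theta[w]^2-\theta^2|w|^2-2\theta\ip yw-C\vartheta\mathfrak m-Cs\vartheta^2\\
&\ge\sum_T\psi_iv_i^2+\frac{|w|^2}{2c}-2\theta[y]_*^2-n^{-0.1}\mathfrak m^2-Cn^{0.1}\vartheta^2 .
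\end{align*}
On the other hand, $\ip{\tilde D\Lambda^2v}v\le Cc^{-1/2}|\Lambda v|^2+c^{1/2}|Dv|^2$, and
\begin{equation}\label{Lv}
|\Lambda v|^2\le2|w|^2+3\sum_T(1-\chi_i)v_i^2,\qquad|Dv|\le|w|+\Big|\sum_Tv_iDe_i\Big| .
\end{equation}
By Lemma \ref{typical}(4), at most $C$ indices have $|M_i|\le n^{-0.01}$. Use the Cauchy--Schwarz inequality on them and Lemma \ref{typical}(2) on the others. If $|u_i|\le2|v_i|$, and $(z_i)$ is either $(y_i)$ or $(De_i)$, this gives
$$
\Big|\sum_Tu_iz_i\Big|^2\le C\sum_Tu_i^2|z_i|^2+Cn^{0.02}\vartheta\,\mathfrak m^2 .
$$
Combining these estimates with \eqref{dual} and $|De_i|^2\le C\delta_i$, we obtain
\begin{equation}\label{matrix}
\ip{(M^2-\tilde D\Lambda^2)v}v\ge\sum_T\big(\tilde\psi_i-n^{-0.09}M_i^2\big)v_i^2-n^{0.2}\vartheta^2,
\end{equation}
where $\tilde\psi_i=\psi_i-C\big(\theta\sigma_i+c^{1/2}\delta_i+c^{-1/2}(1-\chi_i)\big)$. Sum \eqref{matrix} over the spectral decomposition of $H\ge0$. Then apply \eqref{parts} to $\tilde\psi_i$, recalling that $\partial_{e_i}\sigma_i=0$. Lemma \ref{errors}(1), (2) and (5) give \eqref{second}.

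To prove \eqref{third}, take $v=p$ and $y=\sum_Tp_iy_i$. Expanding $p=w+\sum_Tp_ie_i$,
$$
\ip{Mp}p\ge[w]^2-2\ip yw+\sum_TM_ip_i^2-Cs\vartheta^2-Cs\sum_{i\ne j\in T}\varpi_{ij}|p_ip_j| .
$$
By \eqref{dual},
\begin{equation}\label{pp}
2\ip{Mp}p\ge|w|^2+\sum_T(2M_i-C\sigma_i)p_i^2-Cs\vartheta^2-Cs\sum_{i\ne j\in T}\varpi_{ij}|p_ip_j| .
\end{equation}
The last two terms are admissible. Moreover,
$$
(2M_i-C\sigma_i)p_i^2\ge\hat p_i(2p_iM_i-4C\sigma_i)+2M_i\hat p_ip_i^0+2(M_i-C\sigma_i)(p_i^0)^2 .
$$
If $g_i>t_1$, the last two terms are admissible errors, by Lemma \ref{errors}(3) and \eqref{huber}. If $g_i\le t_1$, the middle term is an admissible error by Lemma \ref{errors}(2), and the last is at least $(p_i^0)^2$, because $\sigma_i\le C\eps s$. Finally, \eqref{Lv} gives
$$
|r|^2\le2|w|^2+6\sum_{t_0<g_i\le t_1}\big((p_i^0)^2+2\hat p_i\big),
$$
and \eqref{third} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
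Adding the three estimates of Lemma \ref{three},
$$
\tr(HM^2)+2\ip{Mp}p-\ip{\tilde Dp}G\gtrsim\frac{|r|^2}6+\sum_T\hat p_i\big(E_i-Cc^{-2}\sigma_i\big),
$$
where
$$
E_i=g_i\psi_i-2(a_i-p_i)(M_i-\Theta_i)+2a_iM_i-\ip{\tilde De_i}G .
$$
The vectors $q_i$ were chosen so that, by \eqref{De}, we have the identity
$$
2a_iM_i-\ip{\tilde De_i}G=\frac{2f}\lambda x_i+\Big(\frac{\alpha_i^2}2+\frac{\delta_i}{10}\Big)g_i-2\alpha_iM_i+\frac{2\mu}\lambda(\lambda_i-g_i).
$$
By \eqref{close}, the last term has absolute value at most
$$
C\sqrt{\delta_i}\,(|M_i|+x_i+s\delta_i)+C\delta_iY_i,
$$
and $C\delta_iY_i\le s\delta_i/100+C'\sigma_i$. By \eqref{huber}, both $|M_i-\Theta_i|$ and $\sqrt{\delta_i}|M_i|$ are $o(s\psi_i+s\delta_i)$. Since $g_i>t_0$ and $f/\lambda\ge1/C$,
$$
E_i-Cc^{-2}\sigma_i\ge\frac1C(x_i+s\psi_i+s\delta_i)-C'c^{-2}\sigma_i .
$$
It remains to absorb $c^{-2}\sigma_i$. There are three cases.
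\begin{itemize}
\item If $Y_i^2\le s$, then $c^{-2}\sigma_i\le2c^{-3}\delta_i=o(s\delta_i)$.
\item If $Y_i^2>s$ and $M_i\ge Y_i^2/(10s)$, then $c^{-2}\sigma_i\le31\eps c^{-2}M_i\le31\eps s\psi_i$.
\item Otherwise $Y_i^2>s$ and $g_i>\tau-Y_i^2/(10s)$. As $g_i$ and $Y_i$ are independent, this has probability at most
$$
n^{-1}e^{\sqrt s}\,\E\big[e^{Y_i^2/10}1_{\{Y_i^2>s\}}\big]\le Cn^{-1}e^{\sqrt s-s/10}.
$$
Since $c^{-2}\sigma_i\le s^2\delta_i$, the total contribution of this case is admissible.
\end{itemize}
We have shown that $\tr(HM^2)+2\ip{Mp}p-\ip{\tilde Dp}G\gtrsim\mathcal R/C$. With \eqref{euler} and Lemma \ref{target}, this gives
\begin{align*}
\mathcal LW&\ge2\,\E(f-\lambda')+\E\frac{\mu^2}\lambda-\frac{\dd}{ns^3}-n^{-1500}\\
&\ge2(W-W_n)+\E\frac{\mu^2}\lambda+\frac{\dd}{ns^3}-n^{-1000}.
\end{align*}
This proves the first assertion.

Under the hypothesis of the second, $\dd$ and $\E\mu^2/\lambda$ are at most $n^{-398}$. By Lemma \ref{spikes}, $m=n$ and $|\rho_{ij}|,|q_i-e_i|\le n^{-198}$ for $i\ne j$. Return to the original $f$, whose gradient lies in $K_x\cup\{0\}$, and let $\lambda^0=\max\{\tau,g_1,\dots,g_n\}$. Then $\E|f-\lambda^0|(2+|G|)\le n^{-190}$. Put
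$$
u_i=\min\Big\{1,\big(g_i-\max\{\tau,\max_{j\ne i}g_j\}\big)_+\Big\}.
$$
We have $\E u_i\ge n^{-2}$, and $\nabla\lambda^0=e_i$ where $u_i>0$. Integrating by parts,
$$
\big|\E u_i(\nabla f-e_i)\big|=\big|\E(f-\lambda^0)(u_iG-\nabla u_i)\big|\le n^{-190}.
$$
So $\E(u_i\nabla f)/\E u_i$ is a point of $\mathcal C^*$ within $n^{-188}$ of $e_i$. Since $\ip{e_i}\one=1/a_i$, rescaling these points to lie in $K_x$ finishes the proof.
\end{proof}

\section{The reverse Urysohn inequality}\label{sec:final}

The maximum principle will reduce Theorem \ref{main} to bodies which are very close to a simplex. We treat these first.

\begin{lemma}\label{local}
Let $K$ be a convex body in the affine hull of $\Delta$, and assume that $\Delta$ is a simplex of maximal volume in $K$. If $|K|=(1+\eta)|\Delta|$ with $0<\eta\le n^{-9}$, then $\E h_K(G)<(1+\eta)^{1/(n-1)}w_n$.
\end{lemma}
\begin{proof}
In this proof $e_i$ is the canonical basis and $p_j$ are the coordinates of $p$. For $p\in K$, maximality gives $p_j\le1$, and the volume of $\operatorname{conv}(\Delta,p)$ gives $\sum_j(p_j)_-\le\eta$. Put $r=n^{-4}$ and $K_i=\{p\in K:p_i\ge1-r\}$. Points of $K_i$ are within $3r$ of $e_i$ in the $\ell_1$ norm. For $j\ne i$ let $\theta_{ij}=\max_{p\in K_i}(p_j)_-$, and let $\theta=\sum_{i\ne j}\theta_{ij}$.

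We first bound the volume. The number $1+\eta$ is the integral of $e^{-\sum y_k}$ over the cone generated by $K$. Fix $j$, and for $i\neq j$ choose $p^i\in K_i$ with $p^i_j=-\theta_{ij}$. Let $y'=(y_k)_{k\ne j}$ satisfy $\min y_k\ge4r\|y'\|_1$. Then there are $\mu_i\ge y_i-4r\|y'\|_1\geq0$ such that $\sum\mu_ip^i$ agrees with $y'$ outside the coordinate $j$. So the cone contains $(y',y_j)$ whenever $-\sum_i\mu_i\theta_{ij}\le y_j<0$.

For independent exponential coordinates, the condition on $y'$ fails with probability at most $4rn^2$. It is symmetric in the coordinates and independent of $\|y'\|_1$. Hence this region contributes at least $(1-8rn^2)\sum_i\theta_{ij}$. The regions for different $j$ are disjoint, and therefore
$$
\theta\le(1+2/n)\eta .
$$

We now bound the mean width. Let $G_i$ be the largest coordinate of $G$, let $G_*$ be the second largest, and let $p\in K$ attain $h_K(G)$. Then
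$$
h_K(G)-G_i\le-(1-p_i)(G_i-G_*)+\sum_{j\ne i}(p_j)_-(G_*-G_j).
$$
If $p\in K_i$, this is at most $\sum_j\theta_{ij}(G_*-G_j)$. Otherwise it is at most
$$
\sum_{k<l}\big(2\eta|G|-r|G_k-G_l|\big)_+,
$$
whose expectation is at most $C\eta^2n^3/r\le C\eta n^{-2}$.

Let $\gamma_n$ be the expected gap between the two largest coordinates. Then $\gamma_n\ge1/(Cs)$. Indeed, if $\Phi(t)=1-1/n$, then with probability at least $1/C$ one coordinate exceeds $t+1/s$ and the others are below $t$. By symmetry,
$$
\E\big[1_{\{G_i\text{ is the largest}\}}(G_*-G_j)\big]=\frac{w_n}{n-1}-\frac{\gamma_n}n .
$$
Consequently
$$
\E h_K(G)\le w_n+\eta\Big(\frac{w_n}{n-1}-\frac1{Cns}+\frac{Cs}{n^2}\Big)<w_n\Big(1+\frac{\eta-\eta^2}{n-1}\Big)\le(1+\eta)^{\frac1{n-1}}w_n .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{polar}]
Write the body as $K_x$. For $y\in\mathcal C$ let
$$
b(y)=-\ip{\nabla F(x)}y-\ip{\nabla F(y)}x=2n+\ip{\nabla F(y)-\nabla F(x)}{y-x}\ge2n .
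$$
This function tends to infinity at infinity, and also at the boundary, because $-\ip{\nabla F(y)}x\ge n+F(y)-F(x)$. Differentiating the equation for $F$ gives $\mathcal Lb=b$, so $\mathcal L\log b\le1$.

For $t>0$, the function $W-t\log b$ attains its maximum at some point $y$. There
\begin{equation}\label{maximum}
\mathcal LW(y)\le t\qquad\text{and}\qquad W(y)\ge W(x)+t\log\frac{b(y)}{2n}\ge W(x).
\end{equation}
Applying Proposition \ref{key} at $y$ and letting $t\to0$, we obtain for every $x\in\mathcal C$
\begin{equation}\label{upper}
\E h(G)\le W(x)\le W_n+n^{-1000}\le w_n+n^{-999}.
\end{equation}

In the coordinates adapted to $x$, the section $K'=\overline{\mathcal C}\cap\{\ip\cdot\one=1\}$ is also in Cheng--Yau position, by duality. So it satisfies the same bound. The polar of $K_x-\one/n$ in $\one^\perp$ is $-n(K'-\one/n)$. The same relation holds for $\Delta$, with $\Delta'=\Delta$, and the theorem follows.
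\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Simplices give equality. Indeed, by the polar decomposition it is enough to consider positive definite $T$. Averaging $T$ over the symmetry group of $\Delta_d$ and using convexity gives $w(T\Delta_d)\ge\frac{\tr T}d\,w(\Delta_d)\ge(\det T)^{1/d}w(\Delta_d)$.

Now assume that $K=K_x$ is not a simplex. If $\E h(G)<(|K_x|/|\Delta|)^{1/d}w_n$ there is nothing to prove. Otherwise, Lemma \ref{volume} and \eqref{upper} give
$$
W(x)\ge w_n\qquad\text{and}\qquad|K_x|\le(1+n^{-997})|\Delta| .
$$
Take $t=n^{-500}$ in \eqref{maximum}. Then $\mathcal LW(y)\le2(W(y)-W_n)+n^{-400}$. By Proposition \ref{key}, $K_y$ contains $n$ points whose Gram matrix, in the Euclidean structure at $y$, is within $n^{-100}$ of $I$.

By \eqref{maximum} and \eqref{upper}, $b(y)-2n\le n^{-497}$. Self-concordance \cite{NN} gives $b(y)-2n\ge|y-x|^2/(1+|y-x|)$. Hence $|y-x|\le n^{-248}$ and $\|\nabla^2F(y)-I\|\le n^{-240}$. After rescaling, the $n$ points lie in $K_x$, and their Gram matrix at $x$ is within $2n^{-100}$ of $I$. They span a simplex of volume at least $(1-n^{-98})|\Delta|$.

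Thus the volume of $K$ exceeds that of its largest simplex by a factor $1+\eta$ with $0<\eta\le n^{-9}$. We map that simplex onto $\Delta$, and Lemma \ref{local} gives the strict inequality.
\end{proof}

\end{document}
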